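\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{mcor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbf B}
\newcommand{\oB}{\overline B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Strict convexity without convexity of the target]{Strict convexity of optimal transport potentials without convexity or doubling of the target}
\author{Claude}
\date{Autonomous unpublished manuscript}

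\begin{abstract}
Figalli and Jhaveri proved that the Brenier--McCann potential between two measures that are locally doubling on ellipsoids is strictly convex, provided the target domain is convex. We remove both the convexity and the doubling assumption on the target. It suffices that, on small Euclidean balls, the target measure does not concentrate near hyperplanes. This covers all Lipschitz domains, all log-concave densities, and many fractal measures, in every dimension and with unbounded supports. We also weaken the hypothesis on the source and obtain a power modulus of convexity. The same estimate shows that the optimal map from any bounded Lipschitz domain onto a convex body is H\"older continuous up to the boundary.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu,\nu$ be Borel probability measures on $\R^n$. A \emph{potential from $\mu$ to $\nu$} is a proper lower semicontinuous convex function $u:\R^n\to\R\cup\{+\infty\}$ such that some coupling $\pi$ of $\mu$ and $\nu$ is concentrated on the graph of the subdifferential $\partial u$. Potentials always exist \cite{M}. If the gradient of a convex function pushes $\mu$ to $\nu$, then its lower semicontinuous envelope is a potential.

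\subsection{Previous results}

\emph{Convex targets.} Caffarelli \cite{C2} proved that $u$ is strictly convex in $X$ when $\mu$ and $\nu$ have densities bounded away from $0$ and $\infty$ on bounded open sets $X$ and $Y$, and $Y$ is convex. Cordero-Erausquin and Figalli \cite{CF} treated several unbounded configurations. Figalli and Jhaveri \cite{FJ}, building on Jhaveri and Savin \cite{JS}, proved the following.

\begin{quote}
Let $\mu$ and $\nu$ be concentrated on open sets $X\subset\spt\mu$ and $Y\subset\spt\nu$, with $Y$ convex. Suppose that both measures vanish on Lipschitz hypersurfaces and are doubling on ellipsoids centred in their supports, uniformly on bounded sets. Then $u$ is strictly convex in $X$.
\end{quote}

\noindent They deduced that $\nabla u$ is a locally H\"older homeomorphism of $X$ onto its image.

\emph{Nonconvex targets.} Here the known results concern densities bounded away from $0$ and $\infty$. In the plane strict convexity is classical. For $n\ge3$ it holds on an open set of full measure \cite{FK} and outside an $\mathcal H^{n-1}$-null set \cite{Mo}, but it can fail on large sets \cite{Mo,MR}. Chen, Li, Li, Liu and Wu \cite[Theorem 3.1]{CL1} recently proved strict convexity everywhere for uniform measures on bounded domains when the target is \emph{polyhedral}. For smooth nonconvex targets they obtain a power modulus of convexity outside an exceptional set \cite[Lemma 3.1]{CL2}.

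\emph{Boundary regularity.} Caffarelli \cite{C3} proved global H\"older continuity of the optimal map when both domains are bounded and convex. Jhaveri and Savin \cite{JS} extended this to doubling measures on two such domains. Andriyanova and Chen \cite{AC} allowed the source to be a convex domain with convex holes.

\subsection{New results}

We write $B(x,r)$ and $\oB(x,r)$ for open and closed balls, and $B_r$, $\oB_r$ when $x=0$. A \emph{centred ellipsoid} is the image of $\oB_1$ under an invertible linear map.

\begin{defn}\label{def:doubling}
The measure $\mu$ is \emph{doubling at} a compact set $Z\subset\spt\mu$ if for every $R>0$ there is $C_R$ such that
\[
\mu(z+2E)\le C_R\,\mu(z+E)\quad\text{for all $z\in Z$ and all centred ellipsoids }E\subset\oB_R .
\]
It is \emph{doubling inside} an open set $X\subset\spt\mu$ if it is doubling at each compact subset of $X$.
\end{defn}

The ellipsoids may leave $X$, but the constants may degenerate as their centres approach $\partial X$.

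\begin{defn}\label{def:diffuse}
The measure $\nu$ is \emph{diffuse on} an open set $O$ if for every compact $K\subset O$ and every $\kappa>0$ there are $\delta,\rho_0>0$ such that
\begin{equation}\label{eq:diffuse}
\nu\big(\{y'\in B(y,\rho):\dist(y',H)\le\delta\rho\}\big)\le\kappa\,\nu(B(y,2\rho))
\end{equation}
for all $y\in K\cap\spt\nu$, all $0<\rho\le\rho_0$ and all affine hyperplanes $H$. If $O=\R^n$, we say that $\nu$ is \emph{diffuse}.
\end{defn}

This is a weak form of the absolute decay condition of Kleinbock, Lindenstrauss and Weiss \cite{KLW}. The following examples are verified in Section~\ref{sec:examples}.

\begin{prop}\label{prop:examples}
\leavevmode
\begin{enumerate}[\rm(a)]
\item Let $\nu=g\,dy$, where $g=0$ outside a Borel set $Y$. Suppose that for each $R$ there is $c>0$ with $c\le g(y)\le1/c$ and $|Y\cap B(y,\rho)|\ge c\rho^n$ for $y\in Y\cap B_R$ and $\rho\le1$. Then $\nu$ is diffuse.
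\item Suppose that for each compact $K\subset O$ there are $c,C,s_0>0$ such that, for $y\in K\cap\spt\nu$ and $s\le s_0$, we have $\nu(B(y,2s))\le C\nu(B(y,s))$, and $B(y,s)\cap\spt\nu$ does not lie within distance $cs$ of any hyperplane. Then $\nu$ is diffuse on $O$.
\item If $\nu$ has a bounded density with convex superlevel sets, then $\nu$ is diffuse.
\item If $\mu=f\,dx$ with $f\in L^\infty_{\rm loc}(\R^n)$ and $1/f\in L^\infty_{\rm loc}(X)$, then $\mu$ is doubling inside $X$.
\end{enumerate}
\end{prop}

Part (a) includes Lipschitz domains and finite unions of convex bodies. Part (b) includes all targets allowed in \cite{FJ}, as well as singular measures such as the product of $n$ Cantor measures. Part (c) includes all log-concave densities. These need not be doubling, as the density $c\exp(-1/(1-|y|^2))$ on $B_1$ shows.

\begin{thm}\label{thm:A}
Let $u$ be a potential from $\mu$ to $\nu$. Suppose that $\mu$ is doubling inside an open set $X$ and that $\nu$ is diffuse. Then $u$ is strictly convex in $X$. More precisely, for every compact $A\subset X$ there are $c>0$ and $k\ge2$ such that
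\begin{equation}\label{eq:main}
u(x')\ge u(x)+p\cdot(x'-x)+c|x'-x|^k\qquad(x\in A,\ p\in\partial u(x),\ |x'-x|\le1).
\end{equation}
Moreover, $\partial u(X)$ lies in the interior of the closed convex hull of $\spt\nu$.
\end{thm}

Theorem~\ref{thm:A} contains the main theorem of \cite{FJ} and the strict convexity theorem of \cite{CL1}. The target need not be convex, polyhedral or doubling. The source may vanish arbitrarily fast at $\partial X$, and no condition on Lipschitz hypersurfaces is imposed.

For a nonconvex target the optimal map may be discontinuous. Theorem~\ref{thm:A} says that it is nevertheless injective, with a H\"older inverse on the image of each compact subset of $X$. Pogorelov's example, quoted in \cite{FJ} to explain the convexity assumption, has a target with a cusp, where diffuseness fails.

Our second theorem concerns the map in the opposite direction, up to the boundary.

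\begin{thm}\label{thm:B}
Suppose that $Z=\spt\mu$ is compact and convex with nonempty interior, and that $\mu$ is doubling at $Z$. Let $\nu$ be diffuse with compact support. Then there are $\alpha>0$ and a convex $v\in C^1(\R^n)$ with $\nabla v\in C^{0,\alpha}(\R^n;Z)$ and $(\nabla v)_\#\nu=\mu$.
\end{thm}

In particular, for densities bounded away from $0$ and $\infty$, the optimal map from \emph{any} bounded Lipschitz domain onto a convex body is H\"older continuous up to the boundary. This removes the convexity of the source from the global H\"older estimates of \cite{C3,JS}.

For convex targets we extend the homeomorphism theorem of \cite{FJ}.

\begin{thm}\label{thm:C}
In the setting of Theorem~\ref{thm:A}, suppose also that $\spt\nu=\overline Y$, with $Y$ open and convex, and that $\nu$ is doubling inside $Y$. Then $u\in C^1(X)$, and $\nabla u$ is a homeomorphism of $X$ onto an open set $Y'\subset Y$. Both $\nabla u$ and its inverse are H\"older continuous on compact sets. If $\mu(X)=1$, then $\nu(Y')=1$. If $X$ is convex, $\spt\mu=\overline X$ and $\mu$ is diffuse, then $Y'=Y$.
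\end{thm}

\begin{mcor}\label{cor:D}
The Brenier map between any two log-concave probability densities on $\R^n$ is a diffeomorphism between the interiors of their supports, of class $C^{1,\alpha}_{\rm loc}$ for every $\alpha<1$.
\end{mcor}

\subsection{Method}
We estimate the $\nu$-measure of the set of slopes whose section of height $h$ has mean width at least $d$. Consider those slopes whose sections hardly grow when $h$ is multiplied by a large constant. They form a set that is locally close to a hyperplane, so a small neighbourhood of this set has much larger measure. That neighbourhood is transported into the corresponding sections of height $2h$. A covering lemma then gives a recursion, which forces power decay. A variant of the argument excludes unbounded contact sets.

The covering lemma adapts the Macbeath-region covering argument of convex geometry \cite{BL}, another version of which is used in \cite{CL2}. The idea of gaining mass from many disjoint layers appears in \cite{JS,FJ,CL1}.

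\section{Preliminaries}

Measures are extended to all sets as outer measures. Throughout, $u$ is a potential from $\mu$ to $\nu$ and $v=u^*$ is its Legendre transform. We use the following facts from \cite[\S\S10, 23--25]{R}.
\begin{itemize}
\item We have $y\in\partial u(x)$ if and only if $x\in\partial v(y)$. Thus $v$ is a potential from $\nu$ to $\mu$, and $\partial v(y)$ is the \emph{contact set} of $u$ with its supporting plane of slope $y$.
\item A nonempty set $\partial v(y)$ is bounded if and only if $y\in\inte\dom v$.
\item If $A\subset\inte\dom u$ is compact, then $u$ is Lipschitz on $A$ and $\partial u(A)$ is compact.
\end{itemize}
Since $\mu(\dom u)=1$, every open subset of $\spt\mu$ lies in $\inte\dom u$. Since $\pi$ is concentrated on the graph of $\partial u$, all Borel sets $F,G$ satisfy
\begin{equation}\label{eq:mass}
\mu(F)\le\nu(\partial u(F)),\qquad \nu(G)\le\mu(\partial v(G)).
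\end{equation}

If $\mu$ is doubling at $Z$, then $\inf_{z\in Z}\mu(B(z,1))>0$ by compactness. Iterating the doubling inequality on balls gives $c>0$ and $\beta\ge1$ with
\begin{equation}\label{eq:lower}
\mu(\oB(z,s))\ge cs^\beta\qquad(z\in Z,\ 0<s\le1).
\end{equation}

We use diffuseness through the next two lemmas.

\begin{lemma}\label{lem:flat}
Let $\nu$ be diffuse on $O$, let $K\subset O$ be compact, and let $\kappa>0$. There are $\delta\in(0,1)$ and $\rho_0>0$ with the following property. Suppose that $\rho\le\rho_0$, that $F\subset K$, and that for every $y\in F$ the set $F\cap B(y,\rho)$ lies within distance $\delta\rho$ of some hyperplane. Then
\[
\nu(F)\le\kappa\,\nu(F+B_\rho).
\]
\end{lemma}

\begin{proof}
Choose $\delta,\rho_0$ so that \eqref{eq:diffuse} holds with $2\delta$ and $5^{-n}\kappa$ in place of $\delta$ and $\kappa$. Let $\{y_i\}$ be a maximal $\rho/2$-separated subset of $F\cap\spt\nu$. The balls $B(y_i,\rho/2)$ cover $F\cap\spt\nu$, and
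\[
\nu(F\cap B(y_i,\rho/2))\le5^{-n}\kappa\,\nu(B(y_i,\rho)).
\]
The balls $B(y_i,\rho)$ lie in $F+B_\rho$, and each point belongs to at most $5^n$ of them. Sum over $i$.
\end{proof}

\begin{lemma}\label{lem:surface}
Let $\nu$ be diffuse, let $K$ be compact, and let $\kappa>0$. There are $\delta,\rho_0>0$ such that $\nu(F)\le\kappa\,\nu(F+B_\rho)$ whenever $\rho\le\rho_0$ and $F\subset K$ lies within distance $\delta\rho$ of the boundary of a closed convex set $\Gamma$.
\end{lemma}

\begin{proof}
Let $\delta_1,\rho_1$ be given by Lemma~\ref{lem:flat} for the set $K+\oB_1$ and the constant $1/2$. Choose a $\delta_1/4$-net $e_1,\dots,e_J$ of the unit sphere. Let $\Gamma_j$ be the set of points of $\partial\Gamma$ having an outer unit normal within $\delta_1/4$ of $e_j$. These sets cover $\partial\Gamma$, and
\[
|(a-b)\cdot e_j|\le\tfrac{\delta_1}4|a-b|\qquad(a,b\in\Gamma_j).
\]

Suppose $F'\subset(K+\oB_1)\cap(\Gamma_j+\oB_s)$ and $\sigma:=4s/\delta_1\le\rho_1$. For $y,y'\in F'$ with $|y-y'|<\sigma$,
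\[
|(y-y')\cdot e_j|\le2s+\tfrac{\delta_1}{4}(\sigma+2s)\le\delta_1\sigma .
\]
Hence $\nu(F')\le\frac12\nu(F'+B_\sigma)$. Also $F'+B_\sigma\subset\Gamma_j+\oB_{qs}$, where $q=1+4/\delta_1$.

Choose $m\ge1$ with $J2^{-m}\le\kappa$, and set $\delta=q^{-m}$ and $\rho_0=\min\{1,\rho_1\}$. Apply the preceding step $m$ times, starting from $F_j=F\cap(\Gamma_j+\oB_{\delta\rho})$. The radii $\sigma$ add up to $(q^m-1)\delta\rho<\rho$. So all steps are admissible, and $\nu(F_j)\le2^{-m}\nu(F+B_\rho)$. Sum over $j$.
\end{proof}

\section{A covering lemma for sections}\label{sec:sections}

In this section $\dom u$ has nonempty interior and $\mu$ is doubling at $Z$. We fix $0<r\le R$ and $x_0\in\dom u$ such that
\[
\oB(x_0,r)\cap\dom u\subset Z .
\]
Put $\BB=\oB(x_0,R)$. For $x\in\BB$, $y\in\R^n$ and $h\ge0$, define
\begin{gather*}
D(x,y)=u(x)-x\cdot y-\min_{z\in\BB}\big(u(z)-z\cdot y\big)\ \ge0,\\
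S(y,h)=\{x\in\BB:D(x,y)\le h\},\qquad U_h=\{y\in\R^n:x_0\in S(y,h)\}.
\end{gather*}
The \emph{sections} $S(y,h)$ are nonempty, compact and convex. For $h>0$ they have nonempty interior: contract a ball in $\BB$ on which $u$ is bounded towards a point of $S(y,0)$. If $x\in\BB$ and $y\in\partial u(x)$, then $D(x,y)=0$. For $x,x'\in\BB\cap\dom u$,
\begin{equation}\label{eq:four}
D(x,y)+D(x',y')-D(x,y')-D(x',y)=(y'-y)\cdot(x-x').
\end{equation}

\begin{lemma}\label{lem:cover}
There are $M,C_0\ge1$, depending only on $n,r,R$ and the doubling constants of $\mu$ at $Z$, such that for all $h>0$ and $F\subset U_h$,
\[
\mu\Big(\bigcup_{y\in F}S(y,h)\Big)\le C_0\,\nu\big(\{y':S(y',Mh)\supset S(y,h)\text{ for some }y\in F\}\big).
\]
\end{lemma}

\begin{proof}
Set $\lambda=r/R$, $\theta=\lambda/(4n)$ and $M=4/\theta$. For $y\in F$, John's theorem gives a point $b_y$ and a centred ellipsoid $E_y\subset\oB_R$ with
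\[
b_y+E_y\subset S(y,h)\subset b_y+nE_y .
\]
In particular $S(y,h)-S(y,h)\subset2nE_y$. Let $z_y=x_0+\lambda(b_y-x_0)$. Since $x_0\in S(y,h)$, we have $z_y+\lambda E_y\subset S(y,h)$ and $z_y\in Z$. Put $Q_y=z_y+\frac\lambda2E_y$. We claim that, for every $y'\in\R^n$,
\begin{equation}\label{eq:engulf}
Q_y\cap S(y',h)\ne\emptyset\quad\Longrightarrow\quad S(y,h)\subset S(y',Mh).
\end{equation}

Let $z\in Q_y\cap S(y',h)$ and $x\in S(y,h)$. Then $x'=z+\theta(z-x)$ lies in $z+\frac\lambda2E_y\subset S(y,h)$. On $S(y,h)$ the function $\ell=D(\cdot,y')-D(\cdot,y)$ is affine and at least $-h$, and $\ell(z)\le h$. Therefore
\[
\theta\ell(x)=(1+\theta)\ell(z)-\ell(x')\le3h .
\]
So $D(x,y')\le h+3h/\theta\le Mh$, which proves \eqref{eq:engulf}.

Next, for $m\in S(y,0)$, convexity gives
\begin{equation}\label{eq:dilate}
S(y,Mh)\subset m+M\big(S(y,h)-m\big)\subset z_y+2n(M+1)E_y .
\end{equation}

Choose a maximal pairwise disjoint subfamily $\{Q_{y_i}\}$ of $\{Q_y\}_{y\in F}$. It is countable. Each $Q_y$ meets some $Q_{y_i}\subset S(y_i,h)$. By \eqref{eq:engulf}, \eqref{eq:dilate}, doubling and \eqref{eq:mass},
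\[
\mu\Big(\bigcup_{y\in F}S(y,h)\Big)\le\sum_i\mu\big(z_{y_i}+2n(M+1)E_{y_i}\big)\le C_0\,\mu\Big(\bigcup_iQ_{y_i}\Big)\le C_0\,\nu\Big(\bigcup_i\partial u(Q_{y_i})\Big).
\]
Finally, if $y'\in\partial u(Q_{y_i})$, then $Q_{y_i}$ meets $S(y',0)$. Hence $S(y',Mh)\supset S(y_i,h)$ by \eqref{eq:engulf}.
\end{proof}

\section{Power decay of sections}

For a nonempty compact convex set $S$, let $W(S)$ be its mean width, that is, the average over unit vectors $e$ of $\max_{a,b\in S}(a-b)\cdot e$. There is $c_n\ge1$ with
\[
W(S)\le\diam S\le c_nW(S).
\]
The functional $W$ is continuous in the Hausdorff metric and strictly increasing under inclusion. By scaling and Blaschke's selection theorem, for each $t>0$ there is therefore $\eps\in(0,1]$ such that, for all $d>0$,
\begin{equation}\label{eq:width}
S\subset S',\quad d\le W(S),\quad W(S')\le(1+\eps)d\quad\Longrightarrow\quad S'\subset S+\oB_{d/t}.
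\end{equation}

\begin{prop}\label{prop:decay}
Suppose that $\dom u$ has nonempty interior, $\mu$ is doubling at $Z$, and $\nu$ is diffuse on $O$. Fix a compact set $K\subset O$ and numbers $0<r\le1\le R$ and $L,h_0>0$. There are $c>0$ and $k\ge2$ with the following property. Let $x_0\in\dom u$ satisfy, in the notation of Section~\ref{sec:sections},
\begin{enumerate}[\rm(i)]
\item $\oB(x_0,r)\cap\dom u\subset Z$, and $u$ is $L$-Lipschitz on $\oB(x_0,r)\cap\dom u$;
\item $U_{h_0}\cap\spt\nu\subset K$;
\item $\partial v(K+B_{h_0})\subset\BB$.
\end{enumerate}
Then, for all $x\in\BB$ and all $p\in\partial u(x_0)$ with $|p|\le L$,
\[
u(x)\ge u(x_0)+p\cdot(x-x_0)+c|x-x_0|^k .
\]
\end{prop}

\begin{proof}
We first fix the constants, none of which depends on $x_0$. Take $\beta$ from \eqref{eq:lower} and $M,C_0$ from Lemma~\ref{lem:cover}. Put
\[
\gamma=\beta+1,\qquad\kappa=\frac1{2C_0(2M)^\gamma}.
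\]
Take $\delta,\rho_0$ from Lemma~\ref{lem:flat} for $K$ and $\kappa$. Put $t=3/\delta$ and $\Lambda=2+2c_nt$, and take $\eps$ from \eqref{eq:width}. Finally choose $\tau>0$ and $k\ge\gamma$ such that
\[
t\tau\le\min\{\rho_0,h_0\},\qquad2R\tau\le h_0,\qquad\Lambda^\gamma(1+\eps)^{-k}\le\tfrac12 .
\]

For $h,d>0$ let
\[
G(h,d)=\{y\in U_h\cap\spt\nu:W(S(y,h))\ge d\},\qquad N(h,d)=\nu(G(h,d)).
\]
Steps 1--3 prove that
\begin{equation}\label{eq:rec}
N(h,d)\le N\big(\Lambda h,(1+\eps)d\big)+\kappa C_0\,N(2Mh,d)\qquad\text{if }d\le2R\text{ and }h\le\tau d .
\end{equation}
Fix such $h$ and $d$, and set
\[
F=G(h,d)\setminus G\big(\Lambda h,(1+\eps)d\big),\qquad\rho=th/d .
\]
Then $\rho\le\min\{\rho_0,h_0\}$, and $F\subset K$ by (ii). For $y\in F$ we have $W(S(y,\Lambda h))<(1+\eps)d$, and hence $\diam S(y,\Lambda h)\le2c_nd$.

\smallskip
\emph{Step 1: comparison of nearby sections.} We claim that
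\begin{equation}\label{eq:near}
S(y',h)\subset S(y,\Lambda h)\qquad(y\in F,\ y'\in B(y,\rho)).
\end{equation}
Let $x\in S(y',h)$ and $m\in S(y,0)$. Suppose $D(x,y)>\Lambda h$. The function $D(\cdot,y)$ is finite, convex and lower semicontinuous on $[m,x]$, so it is continuous there. Thus some $x'\in[m,x]$ has $D(x',y)=\Lambda h$. By convexity, $D(x',y')\le D(m,y')+h$. Now \eqref{eq:four} gives
\[
\Lambda h=D(x',y)\le h+\rho|x'-m|\le(1+2c_nt)h ,
\]
a contradiction. This proves \eqref{eq:near}. Combining it with \eqref{eq:width}, we obtain
\begin{equation}\label{eq:close}
S(y,\Lambda h)\subset S(y',h)+\oB_{d/t}\qquad(y\in F,\ y'\in F\cap B(y,\rho)).
\end{equation}

\smallskip
\emph{Step 2: $F$ is locally flat.} Fix $y\in F$ and choose $a,b\in S(y,h)$ with $|a-b|\ge d$. Let $y'\in F\cap B(y,\rho)$. By \eqref{eq:close} there is $a'\in S(y',h)$ with $|a-a'|\le d/t$. By \eqref{eq:four},
\[
(y'-y)\cdot(a'-b)\ge-D(a',y')-D(b,y)\ge-2h .
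\]
Since $\rho d/t=h$, it follows that $(y'-y)\cdot(a-b)\ge-3h$. Exchanging $a$ and $b$ gives $|(y'-y)\cdot(a-b)|\le3h$. So $F\cap B(y,\rho)$ lies within distance $3h/d=\delta\rho$ of the hyperplane $y+(a-b)^\perp$. Lemma~\ref{lem:flat} yields
\begin{equation}\label{eq:gain}
\nu(F)\le\kappa\,\nu(F+B_\rho).
\end{equation}

\smallskip
\emph{Step 3: the preimage of $F+B_\rho$.} Let $y\in F$, $y'\in B(y,\rho)$ and $x\in\partial v(y')$. By (iii), $x\in\BB$, so $D(x,y')=0$. By \eqref{eq:near}, $x\in S(y,\Lambda h)$. By \eqref{eq:close} with both slopes equal to $y$, there is $\bar x\in S(y,h)$ with $|x-\bar x|\le d/t$. Then \eqref{eq:four} gives
\[
D(x,y)\le D(\bar x,y)+(y'-y)\cdot(x-\bar x)\le2h .
\]
Thus $\partial v(F+B_\rho)\subset\bigcup_{y\in F}S(y,2h)$.

A section that contains one of these sets $S(y,2h)$ contains $x_0$ and has mean width at least $d$. So \eqref{eq:mass} and Lemma~\ref{lem:cover} give
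\[
\nu(F+B_\rho)\le\mu\Big(\bigcup_{y\in F}S(y,2h)\Big)\le C_0\,N(2Mh,d).
\]
Together with \eqref{eq:gain}, this proves \eqref{eq:rec}.

\smallskip
\emph{Step 4: iteration.} Let $C_1=\tau^{-\gamma}(2R)^{k-\gamma}$. We claim that
\begin{equation}\label{eq:N}
N(h,d)\le C_1h^\gamma d^{-k}\qquad\text{for all }h,d>0 .
\end{equation}
If $d>2R$, the left side is zero. If $d\le2R$ and $h>\tau d$, the right side is at least $1$. So \eqref{eq:N} holds when $h/d>\tau$.

Suppose it holds whenever $h/d>2^{-j}\tau$. Consider a pair with $d\le2R$ and $2^{-j-1}\tau<h/d\le\tau$. In both terms on the right of \eqref{eq:rec}, the ratio of the two arguments is at least $2h/d$. Hence
\[
N(h,d)\le C_1h^\gamma d^{-k}\big(\Lambda^\gamma(1+\eps)^{-k}+\kappa C_0(2M)^\gamma\big)\le C_1h^\gamma d^{-k}.
\]
Induction on $j$ proves \eqref{eq:N}.

\smallskip
\emph{Step 5: conclusion.} Let $p\in\partial u(x_0)$ with $|p|\le L$. Then
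\[
D(x,p)=u(x)-u(x_0)-p\cdot(x-x_0).
\]
For $0<h\le2Lr$, the section $S(p,h)$ contains $\oB(x_0,h/(2L))\cap\dom u$ by (i). Put $d=W(S(p,h))>0$. By \eqref{eq:lower}, Lemma~\ref{lem:cover} applied to $\{p\}$, and \eqref{eq:N},
\[
ch^\beta\le\mu(S(p,h))\le C_0N(Mh,d)\le Ch^{\beta+1}d^{-k}.
\]
Thus $(\diam S(p,h))^k\le Ch$. After enlarging $C$, this also holds for $h>2Lr$, because $S(p,h)\subset\BB$. For $x\in\BB\cap\dom u$, letting $h\downarrow D(x,p)$ gives $|x-x_0|^k\le CD(x,p)$.
\end{proof}

\begin{cor}\label{cor:local}
Let $\mu$ be doubling inside $X$ and let $\nu$ be diffuse on $O$. If $A\subset X$ is compact and $\partial u(A)\subset O\cap\inte\dom v$, then \eqref{eq:main} holds for some $c>0$ and $k\ge2$.
\end{cor}

\begin{proof}
The set $P=\partial u(A)$ is compact. Choose $s>0$ with $P+\oB_{2s}\subset O\cap\inte\dom v$, and put $K=P+\oB_s$. Choose $r\le1$ with $Z:=A+\oB_r\subset X$. Let $L>0$ be a Lipschitz constant for $u$ on $Z$, so that $P\subset\oB_L$. Choose $R\ge1$ so that $\partial v(P+\oB_{2s})\subset\oB(x_0,R)$ for every $x_0\in A$. Then (i) and (iii) hold for all $x_0\in A$ and $h_0\le s$.

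Condition (ii) holds for all $x_0\in A$ once $h_0$ is small. Otherwise there are $x_j\in A$, $h_j\to0$ and $y_j\notin K$ with
\[
u(x)\ge u(x_j)+y_j\cdot(x-x_j)-h_j\qquad(x\in\oB(x_j,r)).
\]
Then $|y_j|\le L+h_j/r$, and any limit point of $(y_j)$ lies in $P$. This contradicts $\dist(y_j,P)>s$. Now apply Proposition~\ref{prop:decay}.
\end{proof}

\section{Contact sets are bounded}

\begin{prop}\label{prop:bounded}
If $\mu$ is doubling inside $X$ and $\nu$ is diffuse, then $\partial u(X)\subset\inte\dom v$.
\end{prop}

\begin{proof}
Suppose not. Then some unbounded contact set meets $X$. Among all such sets choose one, $\Sigma$, of maximal dimension.

\smallskip
\emph{Step 1: normalization.} Since $X$ is open, it meets the relative interior of $\Sigma$. After translating $\mu$ and $\nu$ and adding a constant to $u$, we may assume that
\[
u\ge0,\qquad\Sigma=\{u=0\},\qquad0\in X\text{ lies in the relative interior of }\Sigma .
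\]
Let $V\neq\{0\}$ be the linear span of $\Sigma$, and let $P=\partial u(0)$, a compact set. Fix $r\in(0,1]$ with $\oB_r\subset X$ and $\oB_r\cap V\subset\Sigma$.

If $y\in P$, then $y\cdot x\le0$ on $\Sigma$, so $y\perp V$. The contact set $\partial v(y)=\{x:u(x)=y\cdot x\}$ therefore contains $\Sigma$. By maximality of the dimension it lies in $V$, where $y\cdot x=0$. Hence
\begin{equation}\label{eq:same}
\{x:u(x)\le y\cdot x\}=\Sigma\qquad\text{for every }y\in P .
\end{equation}

Let $\Omega$ be the set of unit vectors $\omega$ with $[0,\infty)\omega\subset\Sigma$. If $z_j\in\Sigma$ and $|z_j|\to\infty$, every limit point of $z_j/|z_j|$ lies in $\Omega$. In particular $\Omega\ne\emptyset$. Since $v(y)\ge s\,\omega\cdot y$ for all $s>0$ and $\omega\in\Omega$,
\[
\dom v\subset\Gamma:=\{y:y\cdot\omega\le0\text{ for all }\omega\in\Omega\}.
\]

Take $\beta$ from \eqref{eq:lower} for $Z=\oB_r$, and put $\gamma=\beta+1$ and $\kappa=2^{-\gamma-1}$. Take $\delta,\rho_0$ from Lemma~\ref{lem:surface} for $K=P+\oB_1$ and this $\kappa$. Then choose $R\ge1$ so large that
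\begin{equation}\label{eq:R}
\dist(z/R,\Omega)<\delta/2\qquad\text{for all }z\in\Sigma\text{ with }|z|=R .
\end{equation}

We use Section~\ref{sec:sections} with $x_0=0$ and these $r,R$. Now
\[
U_h=\{y:x\cdot y\le u(x)+h\text{ for all }x\in\BB\}.
\]
These sets are compact and decrease to $P$ as $h\downarrow0$. They satisfy
\begin{equation}\label{eq:U}
U_h+B_{th}\subset U_{(1+Rt)h},\qquad|x\cdot y|\le h|x|/r\quad(x\in V,\ y\in U_h).
\end{equation}

\smallskip
\emph{Step 2: a recursion.} Put $M'=M(2+R/r)$. We claim that for each $t\ge4/(\delta r)$, and all $h$ small enough depending on $t$,
\begin{equation}\label{eq:rec2}
\nu(U_h+B_{th})\le C_0\,\nu(U_{M'h})+\kappa\,\nu(U_h+B_{2th}).
\end{equation}

Fix $t$. Suppose that $h_j\to0$, $y_j\in U_{h_j}+B_{th_j}$, $z_j\in\BB$ and $u(z_j)\le y_j\cdot z_j$. The sequence $(y_j)$ is bounded and its limit points lie in $P$. By lower semicontinuity and \eqref{eq:same}, the limit points of $(z_j)$ lie in $\Sigma\cap\BB$. In view of \eqref{eq:R}, the following therefore holds for small $h$. If $y'\in U_h+B_{th}$, $z\in\BB$ and $u(z)\le y'\cdot z$, then
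\begin{equation}\label{eq:limit}
\dist(z,\Sigma\cap\BB)\le1/t,\qquad\text{and}\qquad\dist(z/R,\Omega)<\delta/2\ \text{ if }|z|=R .
\end{equation}
We also take $h$ so small that $th\le\rho_0$ and $U_h+B_{th}\subset K$.

Let $y'=y+w$ with $y\in U_h$ and $|w|<th$, and let $x\in\partial v(y')$. Since $u(0)=0$, we have $u(x)\le y'\cdot x$. By convexity, $u(z)\le y'\cdot z$ for all $z\in[0,x]$.

\emph{Case $x\in\BB$.} By \eqref{eq:limit} there is $\bar x\in\Sigma\cap\BB$ with $|x-\bar x|\le1/t$. By \eqref{eq:U},
\[
D(\bar x,y)=D(0,y)-\bar x\cdot y\le(1+R/r)h .
\]
Since $D(x,y')=0$, identity \eqref{eq:four} gives $D(x,y)\le D(\bar x,y)+w\cdot(x-\bar x)\le(2+R/r)h$.

\emph{Case $x\notin\BB$.} Put $z=Rx/|x|$. By \eqref{eq:limit} there is $\omega\in\Omega$ with $|z/R-\omega|<\delta/2$. From $y\cdot z\le u(z)+h\le y'\cdot z+h$ we get $w\cdot z\ge-h$. Using \eqref{eq:U} and $t\ge4/(\delta r)$,
\[
y'\cdot\omega=y\cdot\omega+w\cdot\frac zR+w\cdot\Big(\omega-\frac zR\Big)\ge-\frac hr-\frac hR-\frac{\delta th}2\ge-\delta th .
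\]
Thus $y'+s\omega\notin\Gamma$ for $s>\delta th$, whereas $y'\in\dom v\subset\Gamma$. Hence $\dist(y',\partial\Gamma)\le\delta th$.

Let $G$ be the set of $y'\in U_h+B_{th}$ with $\dist(y',\partial\Gamma)>\delta th$. Only the first case can occur for $y'\in G$, so
\[
\partial v(G)\subset\bigcup_{y\in U_h}S\big(y,(2+R/r)h\big).
\]
By \eqref{eq:mass} and Lemma~\ref{lem:cover}, $\nu(G)\le C_0\nu(U_{M'h})$. By Lemma~\ref{lem:surface}, the rest of $U_h+B_{th}$ has measure at most $\kappa\,\nu(U_h+B_{2th})$. This proves \eqref{eq:rec2}.

\smallskip
\emph{Step 3: choice of scales.} Let $a(h)=\nu(U_h)$, and choose $L\ge1$ with $\partial u(\oB_r)\subset\oB_L$. If $|x|\le r$ and $y\in\partial u(x)$, then $D(0,y)=x\cdot y-u(x)\le L|x|$. So $\partial u(\oB_{h/L})\subset U_h$ for small $h$. By \eqref{eq:mass} and \eqref{eq:lower}, $a(h)\ge ch^\beta$ for small $h$, and therefore $a(h)h^{-\gamma}\to\infty$ as $h\to0$.

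Choose $h_j\ge1/j$ with
\[
a(h_j)h_j^{-\gamma}\ge\tfrac12\sup_{h\ge1/j}a(h)h^{-\gamma}.
\]
The suprema are finite and tend to infinity. Since $a\le1$, we have $h_j\to0$. By construction,
\[
a(sh_j)\le2s^\gamma a(h_j)\qquad\text{for all }s\ge1 .
\]
Define
\[
\psi(t)=\limsup_{j\to\infty}\frac{\nu(U_{h_j}+B_{th_j})}{a(h_j)} .
\]
By \eqref{eq:U} and \eqref{eq:rec2}, for $t\ge4/(\delta r)$,
\[
\psi(t)\le2(1+Rt)^\gamma,\qquad\psi(t)\le2C_0(M')^\gamma+2^{-\gamma-1}\psi(2t).
\]
Iterate the second inequality. By the first, the remainder $2^{-m(\gamma+1)}\psi(2^mt)$ tends to zero as $m\to\infty$. Hence $\psi(t)\le4C_0(M')^\gamma$ for all $t\ge4/(\delta r)$.

On the other hand, $U_h$ lies within distance $h/r$ of a hyperplane, by \eqref{eq:U}. Given $\kappa'>0$, Lemma~\ref{lem:flat} with $\rho=th$ therefore shows that $\psi(t)\ge1/\kappa'$ for all large $t$. This is a contradiction when $\kappa'$ is small.
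\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Proposition~\ref{prop:bounded} and Corollary~\ref{cor:local} give \eqref{eq:main}. In particular, every contact set that meets $X$ is a single point.

Let $\Gamma$ be the closed convex hull of $\spt\nu$. Set $\tilde v=v$ on $\Gamma$ and $\tilde v=+\infty$ elsewhere, and let $\tilde u=\tilde v^*$. For $(x,y)\in\spt\pi$ we have $x\in\partial\tilde v(y)$ and $\tilde u(x)=x\cdot y-v(y)=u(x)$. So $\tilde u$ is a potential from $\mu$ to $\nu$ that agrees with $u$ on a dense subset of $X$. Both functions are continuous on $X$, so they agree there. Proposition~\ref{prop:bounded} applied to $\tilde u$ gives
\[
\partial u(X)=\partial\tilde u(X)\subset\inte\dom\tilde v\subset\inte\Gamma.\qedhere
\]
\end{proof}

By convexity, \eqref{eq:main} extends to $|x'-x|>1$ with $c|x'-x|$ as the last term. Adding the inequalities at two points of $A$ gives the H\"older estimate for the inverse map:
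\begin{equation}\label{eq:inverse}
|p-p'|\ge c\min\{1,|x-x'|\}^{k-1}\qquad(x,x'\in A,\ p\in\partial u(x),\ p'\in\partial u(x')).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take any potential $u_0$, with coupling $\pi$, and choose $L>0$ with $\spt\nu\subset\oB_L$. The function
\[
u_1(x)=\sup_{(x',y')\in\spt\pi}\big(u_0(x')+y'\cdot(x-x')\big)
\]
is at most $u_0$, and is an $L$-Lipschitz potential with the same coupling. Let $u=u_1$ on $Z$ and $u=+\infty$ elsewhere. This is again a potential, and at each point of $Z$ it has a subgradient of norm at most $L$. Its Legendre transform $v$ is finite on $\R^n$, and $\partial v(\R^n)\subset Z$.

Proposition~\ref{prop:decay} applies at every $x_0\in Z$, with $K=\spt\nu$, $r=h_0=1$ and $R=1+\diam Z$. Let $x_i\in\partial v(y_i)$ for $i=1,2$, and take $x_0=(x_1+x_2)/2$. Then
\[
2c\Big|\frac{x_1-x_2}2\Big|^k\le u(x_1)+u(x_2)-2u(x_0)\le\tfrac12(y_1-y_2)\cdot(x_1-x_2).
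\]
Hence $|x_1-x_2|\le C|y_1-y_2|^{1/(k-1)}$. So $v$ is differentiable and $\nabla v$ is H\"older continuous on $\R^n$. Since $\pi$ is concentrated on the pairs $(\nabla v(y),y)$, we have $(\nabla v)_\#\nu=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Theorem~\ref{thm:A}, the set $Y':=\partial u(X)$ lies in $Y$, and for each $y\in Y'$ the set $\partial v(y)$ is a single point of $X$. By Proposition~\ref{prop:examples}(b), $\mu$ is diffuse on $X$. We may therefore apply Corollary~\ref{cor:local} with the roles of $\mu$ and $\nu$ exchanged. It shows that $v$ satisfies \eqref{eq:main} on every compact subset of $Y'$.

For $x\in X$, the set $\partial u(x)$ is a contact set of $v$ that meets $Y'$, so it is a single point. Thus $u$ is differentiable, hence $C^1$, in $X$, and $\nabla u$ is injective there. By invariance of domain, $Y'$ is open and $\nabla u:X\to Y'$ is a homeomorphism. The H\"older bounds are \eqref{eq:inverse} for $v$ and for $u$.

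By \eqref{eq:mass}, $\nu(Y')\ge\mu(X)$. Under the last hypotheses of the theorem, Theorem~\ref{thm:A} applied to $v$ gives $\partial v(Y)\subset X$, and so $Y'=Y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Let $f,g$ be the densities, and let $X,Y$ be the interiors of their supports. Both densities are bounded and have convex superlevel sets. They are positive and locally Lipschitz in $X$ and $Y$ respectively. By Proposition~\ref{prop:examples}(c),(d) and Theorem~\ref{thm:C}, $\nabla u:X\to Y$ is a locally H\"older homeomorphism.

Consequently $|\nabla u(F)|=\int_Ff/g(\nabla u)\,dx$ for Borel sets $F\subset X$. That is, $u$ is a strictly convex Alexandrov solution of $\det D^2u=f/g(\nabla u)$. By Caffarelli's theorem \cite{C1}, such a solution is locally $C^{2,\alpha}$ wherever the right side is positive and $C^{0,\alpha}$, with $0<\alpha<1$. So $u\in C^2(X)$. The right side is then locally Lipschitz, which gives $u\in C^{2,\alpha}_{\rm loc}(X)$ for all $\alpha<1$. The same argument applies to $v$.
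\end{proof}

\section{Examples}\label{sec:examples}

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
In (a)--(c), fix a compact set $K$, a point $y\in K\cap\spt\nu$, a hyperplane $H$, and a radius $\rho$ that is small depending on $K$. Let $F$ be the set measured on the left of \eqref{eq:diffuse}. Constants may depend on $K$.

(a) We have $\nu(F)\le C\delta\rho^n$. Since $y\in\overline Y$, we also have $\nu(B(y,2\rho))\ge c\rho^n$.

(b) We use the standard porosity argument, with the constants of a compact neighbourhood of $K$ in $O$. We may assume $c\le1$. Let $\delta\rho\le s\le\rho/2$, and let $\{y_i\}$ be a maximal $s$-separated subset of $F\cap\spt\nu$. Choose $z_i\in B(y_i,s)\cap\spt\nu$ with $\dist(z_i,H)>cs$. By doubling,
\[
\nu(B(y_i,s))\le\nu(B(z_i,2s))\le C'\nu(B(z_i,cs/2)).
\]
The balls $B(z_i,cs/2)\subset B(y_i,2s)$ have bounded overlap, and they lie in the layer
\[
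L_s=\{y'\in B(y,2\rho):cs/2<\dist(y',H)<3s\}.
\]
Hence $\nu(F)\le C''\nu(L_s)$. The number of pairwise disjoint layers $L_s$ with $\delta\rho\le s\le\rho/2$ tends to infinity as $\delta\to0$. Summing over these layers gives \eqref{eq:diffuse}.

(c) Let $g$ be the density. For some $\lambda>0$ the convex set $\{g>\lambda\}$ has positive volume, so it contains a ball $B(q,2r)$. Let $e$ be a unit normal to $H$. Choose $w\in\{q+re-y,\ q-re-y\}$ with $|w\cdot e|\ge r$. Then $|w|\le L:=r+\max_{z\in K}|q-z|$.

If $\rho\le r$ and $y'\in B(y,\rho)$, then $y'+w\in B(q,2r)$. Hence
\[
g(y'+sw)\ge\min\{g(y'),\lambda\}\ge\frac{\lambda}{\sup g}\,g(y')\qquad(0\le s\le1).
\]
The translates $F+(3j\delta\rho/r)w$, for integers $0\le j\le r/(3\delta L)$, are pairwise disjoint and lie in $B(y,2\rho)$. Each has measure at least $\lambda\nu(F)/\sup g$. So $\nu(F)\le C\delta\,\nu(B(y,2\rho))$.

(d) Let $Z\subset X$ be compact, and choose $r\le R$ with $Z+\oB_r\subset X$. For $z\in Z$ and $E\subset\oB_R$, we have $\mu(z+2E)\le C|E|$ and $\mu(z+E)\ge\mu(z+\frac rRE)\ge c|E|$.
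\end{proof}

We finish by showing that neither hypothesis of Theorem~\ref{thm:A} can be omitted. We use a Pogorelov-type example due to Caffarelli \cite{C4}. Let $n\ge3$, write $x=(x',x_n)$ and $s=|x'|$, and let $X=\{s<1,\ |x_n|<1/3\}$. Set
\[
u=s+s^{n/2}(1+x_n^2)\ \text{ on }\overline X,\qquad u=+\infty\ \text{ elsewhere}.
\]
This function is convex and vanishes on the axis $\{s=0\}\cap X$. Off the axis,
\[
\det D^2u=\frac n2\Big(1+\frac n2s^{n/2-1}(1+x_n^2)\Big)^{n-2}\big(n-2-(n+2)x_n^2\big),
\]
which is bounded away from $0$ and $\infty$. So $\nabla u$ is a diffeomorphism of $X\setminus\{s=0\}$ onto a bounded open set $Y$.

\emph{The target.} Let $\mu$ be uniform on $X$ and let $\nu=(\nabla u)_\#\mu$. The density of $\nu$ is bounded away from $0$ and $\infty$ on $Y$, yet $u$ is not strictly convex. Here $|y_n|\le C(|y'|-1)^{n/(n-2)}$ on $Y$. So $Y$ has a cusp, and only the volume condition in Proposition~\ref{prop:examples}(a) fails.

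\emph{The source.} Now let $\nu$ be uniform on a ball containing $Y$, and let $\mu=(\nabla u^*)_\#\nu$. The subgradients of $u$ along the axis in $X$ lie in the null set $\{y_n=0\}$. So on $X$ the measure $\mu$ has density proportional to $\det D^2u$, and its remaining mass lies on $\partial X$. The target is diffuse, and $u$ is a potential that is not strictly convex in $X$. Thus in Definition~\ref{def:doubling} it would not suffice to test only ellipsoids contained in $X$.

\end{document}
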